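# Sharp formality thresholds for the little discs operads

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tamarkin proved that the chain operad of little 2-discs is formal over $\mathbb Q$. We determine, arity by arity, the rings over which this remains true. As a planar (non-symmetric) operad, it is formal through arity $N$ over a commutative ring $R$ if and only if $(N-2)!$ is invertible in $R$. In particular, planar formality fails in every characteristic $p>0$, and it first fails in arity $p+2$. This answers a question of Salvatore, who settled the case $p=2$. For the little $n$-discs, $n\ge2$, we find the exact threshold for formality as a shuffle operad, where all compositions are kept but the symmetric group actions are forgotten. In characteristic $p$ the first failure is in arity $(p-1)(n-1)+3$.

## 1. Introduction

Let $\mathcal D_n$ be the little $n$-discs operad, without operations of arity zero. A symmetric operad has an underlying shuffle operad [DK], which in turn has an underlying planar operad. Hence symmetric formality implies shuffle formality, which implies planar formality.

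A morphism of dg operads is an **$N$-equivalence** if it is a quasi-isomorphism in arities $\le N$. A dg operad is **formal through arity $N$** if a zigzag of $N$-equivalences connects it to its homology.

### Previous results

Tamarkin [Ta] proved that $C_*(\mathcal D_2;\mathbb Q)$ is formal. Formality in characteristic zero for all $n$ is due to Kontsevich [Ko] and Lambrechts–Volić [LV], with descent to $\mathbb Q$ in [GNPR]. In characteristic $p$ the following was known.

* Cirici–Horel [CH] for $n=2$, and Boavida de Brito–Horel [BH1] in general, proved formality of $C_*(\mathcal D_n;\mathbb F_p)$ in homological degrees $\le(n-1)(p-2)$. This gives formality through arity $p-1$. Symmetric formality fails in arity $p$, because of the action of $\Sigma_p$ [CH, Remark 6.9].
* Salvatore [Sa1] proved that $C_*(\mathcal D_2;\mathbb F_2)$ is not formal as a planar operad, by a computation in arity 4. He asked what happens for odd $p$. The introduction of [BH1] also asks whether his obstruction is special to characteristic 2.
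* The *map* $C_*(\mathcal D_1)\to C_*(\mathcal D_2)$ is not planar formal in any positive characteristic. Moriya [Mo] proves this for $p=3$ and reports Salvatore's observation that the general case follows from a theorem of Goodwillie. This does not decide formality of the target, since the map is also non-formal in characteristic zero.
* Marino–Salvatore [MS] found a nonzero higher differential in the related Sinha spectral sequence for $n=3$, $p=2$.

### The result

**Theorem.** *Let $R$ be a commutative ring, $n\ge2$ and $N\ge3$.*

**(A)** *$C_*(\mathcal D_2;R)$ is formal through arity $N$ as a planar operad if and only if $(N-2)!$ is invertible in $R$.*

**(B)** *$C_*(\mathcal D_n;R)$ is formal through arity $N$ as a shuffle operad if and only if every prime $p$ with $(p-1)(n-1)+3\le N$ is invertible in $R$.*

**(C)** *$C_*(\mathcal D_n;R)$ is formal through arity $N$ as a symmetric operad if and only if $N!$ is invertible in $R$.*

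Together with rational formality, this gives:

**Corollary.** *$C_*(\mathcal D_2;R)$ is formal as a planar operad if and only if $R$ is a $\mathbb Q$-algebra. For every $n\ge2$, the same holds for $C_*(\mathcal D_n;R)$ as a shuffle operad.*

The main new results are the planar obstruction in (A) at all odd primes and the shuffle obstruction in (B) for all $n$ and $p$. Both occur in the lowest possible arity.

The "if" directions use the weight method of Sullivan, as developed in [GNPR, Pe, CH, BH1, DH]. We follow it with a descent argument, in the spirit of the Kaledin-class criteria of [Em], to reach the optimal rings. Part (C) was known over prime fields and is included because the same proof gives it.

We do not determine the *planar* threshold for $n\ge3$. In that case (B) gives only a range in which planar formality holds.

## 2. Preliminaries

Complexes are homologically graded, and the Koszul sign rule applies. Chains are normalized singular chains, made into operads by the Eilenberg–Zilber map.

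A surjection $g:S\to T$ of finite totally ordered sets is a **shuffle surjection** if $t\mapsto\min g^{-1}(t)$ is increasing. A shuffle operad has associative and unital compositions
$$P(T)\otimes\bigotimes_{t\in T}P(g^{-1}t)\longrightarrow P(S)$$
for all shuffle surjections $g$. A planar operad has them only for monotone $g$. The underlying shuffle operad of a free symmetric operad is free [DK].

We use four known facts.

**(F1)** [Co] Put $H=H_*(\mathcal D_n;\mathbb Z)$. Each $H(k)$ is free of finite rank and is concentrated in the degrees $j(n-1)$ with $0\le j\le k-1$. We call $j$ the *weight*. The degree-zero part is the commutative operad $\mathrm{Com}$. As a symmetric operad, $H$ is generated by $H(2)$. We write $H_R=H\otimes R=H_*(\mathcal D_n;R)$.

**(F2)** [Sa2, LV] The operad $\mathcal D_n$ is weakly equivalent to the Fulton–MacPherson operad $\mathrm{FM}_n$. The space $\mathrm{FM}_n(1)$ is a point, and $\mathrm{FM}_n(k)$ is equivariantly homotopy equivalent to the configuration space $\mathrm{Conf}_k(\mathbb R^n)$. An injection $a:\{1,\dots,q\}\to S$ gives a map $\rho_a:\mathrm{FM}_n(S)\to\mathrm{FM}_n(q)$ forgetting the other points. If $g:S\to T$ is a surjection and $ga$ is injective, composition along $g$ satisfies
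$$\rho_a\big(x\circ(y_t)_{t\in T}\big)=\rho_{ga}(x).$$

**(F3)** [Fr] The cobar-bar map $\Omega BH\to H$ is a quasi-isomorphism over $\mathbb Z$. The operad $\mathrm{Com}$ is Koszul over $\mathbb Z$. Thus there is a quasi-isomorphism $C_\infty\to\mathrm{Com}$, where $C_\infty$ is free as a graded operad on finitely generated free abelian groups placed in arity $k\ge2$ and degree $k-2$.

**(F4)** [Dr, BH1, BH2] For every prime $p$ and every $u\in\mathbb Z_p^\times$, there is a zigzag of quasi-isomorphisms of symmetric operads from $C_*(\mathcal D_n;\mathbb Z_p)$ to itself that induces multiplication by $u^j$ in weight $j$.

Here is how (F4) follows from the cited statements. The pro-$p$ Grothendieck–Teichmüller group acts on the $p$-completion of $\mathcal D_n$. On $H_{n-1}$ in arity 2 it acts through the cyclotomic character, which surjects onto $\mathbb Z_p^\times$ [BH1, Theorem E].

* For $n=2$ this is Drinfeld's action on the pro-$p$ operad of parenthesized braids. Take continuous $\mathbb Z_p$-chains of its nerve. This models $C_*(\mathcal D_2;\mathbb Z_p)$, because pure braid groups have the same mod $p$ cohomology as their pro-$p$ completions.
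* For $n\ge3$, use the action on the Bousfield completion [BH2, §2]. Rectify to strict operads as in [BH1, §10], and apply the lax symmetric monoidal functor $\lim_r C_*(-;\mathbb Z/p^r)$. By [BH2, §1] the result models $C_*(\mathcal D_n;\mathbb Z_p)$.

In both cases (F1) determines the action on homology in all arities.

Call a dg operad **$N$-cellular** if it is built from the trivial operad by a well-ordered sequence of steps of the following kind. Each step freely adjoins a graded projective module $V$ in a single arity $k$ with $2\le k\le N$, and $dV$ lies in the operad already built. In the symmetric case, projective means projective over $R[\Sigma_k]$.

**Lemma 2.1.** *Let $\mathcal F$ be $N$-cellular, and let a zigzag of $N$-equivalences connect $P$ and $Q$. For every morphism $\mathcal F\to Q$ there is a morphism $\mathcal F\to P$ inducing the same map on homology in arities $\le N$, under the identification given by the zigzag. This holds for planar, shuffle and symmetric operads.*

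*Proof.* It suffices to treat one $N$-equivalence $P\to Q$, since in the other direction we can compose.

For $2\le k\le N$, choose a contractible complex $K(k)$ surjecting onto $Q(k)$, equivariantly in the symmetric case. Let $P'$ be the coproduct of $P$ and the free operad on $K$. As a complex, $P'$ is the direct sum of $P$ and of tensor products containing a factor $K(k)$. No coinvariants occur, because there are no operations of arity zero.

So $P\to P'$ is a quasi-isomorphism. It has a retraction $r$ with $r(K)=0$. The induced map $q:P'\to Q$ is surjective with acyclic kernel in arities $2,\dots,N$. Hence $\mathcal F\to Q$ lifts through $q$, one step at a time. Compose the lift with $r$. ∎

## 3. The planar obstruction

In this section $n=2$ and operads are planar. Rotating the plane through a full turn gives an automorphism of an $A_\infty$-structure in $C_*(\mathcal D_2)$. We show that no such automorphism exists in the homology operad in characteristic $p$.

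### 3.1. An automorphism of an $A_\infty$-structure

For a dg operad $P$, let $P^s$ be its aritywise tensor product with the endomorphism operad of a free module of rank one in degree 1. An element of $P(k)$ of degree $i$ has degree $i-k+1$ in $P^s(k)$.

For sums $x,y$ of elements of various arities in $P^s$, and for $f=1+f_2+f_3+\cdots$ of degree zero, put
$$x\circ y=\sum_i x\circ_i y,\qquad [x,y]=x\circ y-(-1)^{|x||y|}y\circ x,\qquad x\odot f=\sum_k x_k(f,\dots,f).$$
Here $x_k$ is the component of arity $k$.

We recall the usual interpretation of these operations. The operad $P^s$ acts faithfully on its free algebra $V=\bigoplus_kP^s(k)$. Let $T=\bigoplus_{q\ge1}V^{\otimes q}$, with the reduced deconcatenation coproduct $\Delta$. Let $\pi_q:T\to V^{\otimes q}$ be the projections, and put $\pi=\pi_1$.

An element $x$ determines a coderivation $\hat x$ of $T$ with $\pi\hat x=x$. The element $f$ determines a coalgebra map $F$ with $\pi F=f$. Then
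$$\pi\hat x\hat y=x\circ y,\qquad \pi\hat xF=x\odot f,\qquad \pi F\hat x=f\circ x.$$

An **$A_\infty$-structure through arity $N$** in $P$ is an element $m=m_2+\dots+m_N$ of degree $-1$ in $P^s$ satisfying
$$dm+m\circ m=0\tag{1}$$
in arities $\le N$. An **isotopy** from $m$ to $m'$ is an element $f=1+f_2+\dots+f_N$ of degree zero satisfying
$$df+m'\odot f-f\circ m=0\tag{2}$$
in arities $\le N$.

These are the standard equations for $A_\infty$-algebras and their morphisms. They define a square-zero differential on the free operad on the symbols $m_k,m'_k,f_k$. So when they are solved inductively, the required value of $dm_k$ or $df_k$ is a cycle.

Setting $m'=m$, we see that pairs $(m,f)$, with $f$ an isotopy from $m$ to itself, are the morphisms out of an $N$-cellular operad. In that operad $m_2$ and $f_2$ are cycles.

**Proposition 3.1.** *For all $R$ and $N$, the operad $C_*(\mathcal D_2;R)$ contains such a pair $(m,f)$ in which $[m_2]$ generates $H_0(\mathcal D_2(2);R)$ and $[f_2]$ generates $H_1(\mathcal D_2(2);R)$.*

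*Proof.* Let $I(k)\subset\mathcal D_2(k)$ consist of the configurations centred on the horizontal axis and numbered from left to right. These convex spaces form a planar suboperad.

Let $W(k)$ be the space of paths $\gamma:[0,1]\to\mathcal D_2(k)$ with $\gamma(0)\in I(k)$. Pointwise composition makes $W$ a planar operad of contractible spaces. It plays the role of the braided operads used in [Ta]. Evaluation $e(\gamma)=\gamma(1)$ is an operad map to $\mathcal D_2$.

Rotation $r_\vartheta$ of all centres by an angle $\vartheta$ is an automorphism of $\mathcal D_2$. Therefore
$$(\tau\gamma)(t)=r_{2\pi t}\,\gamma(t)$$
defines an operad map $\tau:W\to W$ with $e\tau=e$.

We work in $C_*(W;R)$. Let $\tilde m_2$ be the constant path at some $c\in I(2)$. The cycle that $\tilde m_3$ must bound is a difference of two points. For $k>3$, the cycle that $\tilde m_k$ must bound has positive degree. So $\tilde m_2$ extends to a solution $\tilde m$ of (1).

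The family $s\mapsto(t\mapsto r_{2\pi st}c)$ is a path in $W(2)$ from $\tilde m_2$ to $\tau\tilde m_2$. Take it, with the appropriate sign, as $\tilde f_2$. For $k\ge3$, the cycle that $\tilde f_k$ must bound has degree $k-2>0$. So we obtain an isotopy $\tilde f$ from $\tilde m$ to $\tau\tilde m$.

Now apply $e$. The chain $e(\tilde f_2)$ is, up to sign, one full rotation of $c$. It generates $H_1(\mathcal D_2(2);R)$. ∎

### 3.2. The graph operad

The tori $(S^1)^{\binom k2}$, with coordinates indexed by pairs $a<c$ in $\{1,\dots,k\}$, form a planar operad (cf. [Si]). In $x\circ_i y$, a pair lying inside the inserted block takes its coordinate from $y$. Every other pair takes its coordinate from $x$, after collapsing the block to $i$.

The homology operad is the graph operad
$$G(k)=\Lambda(E^k),\qquad E^k=\mathbb Z\{e_{ac}:1\le a<c\le k\},\qquad |e_{ac}|=1.$$

Recording the directions between centres gives maps $\mathcal D_2(k)\to(S^1)^{\binom k2}$. They commute with $\circ_i$ up to homotopy. Indeed, for a pair with exactly one index in the block, move that centre linearly to the centre of the $i$-th disc. We obtain an operad map
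$$H\to G$$
that is an isomorphism in arity 2.

The compositions of tori are group homomorphisms. So each $\circ_i:G(k)\otimes G(l)\to G(k+l-1)$ is a homomorphism of exterior algebras. Put $\sigma_k=\sum_{a<c}e_{ac}$. This homomorphism sends $\sigma_k\otimes1+1\otimes\sigma_l$ to $\sigma_{k+l-1}$. Hence
$$\theta(x)=\sigma_k\wedge x\qquad(x\in G(k))$$
is an operad derivation of degree 1 of $G$, and therefore of $G^s$.

Let $\mu,b\in G^s(2)$ correspond to $1$ and $e_{12}$. They have degrees $-1$ and $0$. We have $\mu\circ\mu=0$ and $\theta\mu=b$. Put $\delta=[\mu,-]$. Applying $\theta$ to $\mu\circ\mu=0$ gives $\delta b=0$.

On $\Lambda^jE^k$, the operator $\delta$ is the Hochschild differential $\sum_{i=0}^{k+1}(-1)^id^i$, up to a sign depending only on $j$ and $k$. Here $d^0$ and $d^{k+1}$ add an isolated first or last vertex, and $d^i$ for $1\le i\le k$ doubles the vertex $i$.

These cofaces are the exterior powers of those of $E^\bullet$. Moreover, $E^\bullet$ is the cosimplicial group of reduced cochains on the simplicial sphere $\Delta[2]/\partial\Delta[2]$. Indeed, a monotone surjection $\{0,\dots,k\}\to\{0,1,2\}$ is determined by the positions $a<c$ of its two jumps.

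Fix a prime $p$ and a field $\Bbbk$ of characteristic $p$.

**Lemma 3.2.** *For $2\le j\le p-1$, every $\delta$-cocycle in $\Lambda^jE^{j+1}\otimes\Bbbk$ is a coboundary.*

*Proof.* Since $j!$ is invertible, $\Lambda^jE^\bullet\otimes\Bbbk$ is a direct summand of the cosimplicial vector space $(E^\bullet)^{\otimes j}\otimes\Bbbk$. By the Eilenberg–Zilber and Künneth theorems, the latter has cohomology only in degree $2j$. Finally, $2j\ne j+1$. ∎

Define $b^{(i)}=\pi\hat b^{\,i}\in G^s(i+1)$. Thus $b^{(0)}=1$ and $b^{(i+1)}=b^{(i)}\circ b$. Put
$$c_i=\frac1p\binom pi,\qquad \zeta=\sum_{i=1}^{p-1}c_i\,\mu\big(b^{(i)},b^{(p-i)}\big)\in G^s(p+2).$$

**Lemma 3.3.** *The element $\zeta$ is not a $\delta$-coboundary in $G^s\otimes\Bbbk$.*

The functional used in the proof is a form of Turchin's divided product of two stars [Tu]. Moriya [Mo] suggested studying its differentials in characteristic $p$.

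*Proof.* We work over $\mathbb Z$. Since $\delta b=0$, we have $\hat b^{\,p}\hat\mu=\hat\mu\hat b^{\,p}$. Applying $\pi$ and using that $\hat b$ is a coderivation gives
$$b^{(p)}\circ\mu=\sum_{i=0}^p\binom pi\mu\big(b^{(i)},b^{(p-i)}\big).$$
Hence
$$\delta b^{(p)}=-p\,\zeta.\tag{3}$$

Let $\omega_{ac}$ be the basis dual to $e_{ac}$. Define functionals on $\Lambda^pE^{p+1}$ and $\Lambda^pE^{p+2}$ by
$$\psi=\omega_{12}\omega_{13}\cdots\omega_{1,p+1},\qquad \phi=\sum_{2\le u<v\le p+2}(-1)^{u+v}\Gamma_{uv},$$
where
$$\Gamma_{uv}=\omega_{uv}\prod_{\substack{2\le w\le p+2\\ w\ne u,v}}\omega_{1w}$$
and the product is taken in increasing order of $w$.

The transpose $\partial_i$ of $d^i$ is an algebra homomorphism. For $1\le i\le p+1$ it identifies the vertices $i$ and $i+1$, and it sends $\omega_{i,i+1}$ to zero. We compute each $\partial_i\phi$.

* The outer faces $\partial_0$ and $\partial_{p+2}$ kill every $\Gamma_{uv}$, because this graph has no isolated vertex.
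* Let $2\le i\le p+1$. If $\{i,i+1\}=\{u,v\}$, then $\partial_i\Gamma_{uv}=0$. If the two sets are disjoint, $\partial_i\Gamma_{uv}$ has a repeated factor and vanishes. The remaining terms are paired by exchanging $i$ and $i+1$. Paired graphs have the same image and opposite coefficients. So $\partial_i\phi=0$.
* We have $\partial_1\Gamma_{uv}=0$ unless $u=2$. For each of the $p$ values $v=3,\dots,p+2$, we have $\partial_1\Gamma_{2v}=(-1)^{v-3}\psi$. So $\partial_1\phi=-p\psi$.

Therefore
$$\phi\,\delta=\pm p\,\psi.\tag{4}$$

Next we show that $\psi(b^{(p)})=\pm1$. Every monomial of $b^{(i)}\circ_r b$ contains $e_{r,r+1}$. So the star $e_{12}\cdots e_{1,i+2}$ can occur only for $r=1$. Its coefficient there is, up to sign, the coefficient of $e_{12}\cdots e_{1,i+1}$ in $b^{(i)}$. The claim follows by induction.

Now (3) and (4) give $\phi(\zeta)=\pm1$. By (4), $\phi$ vanishes on coboundaries modulo $p$. ∎

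### 3.3. The truncated logarithm

**Proposition 3.4.** *In $G\otimes\Bbbk$ there is no $A_\infty$-structure $m$ through arity $p+2$ with an isotopy $f$ from $m$ to itself such that $m_2\ne0$ and $f_2\ne0$.*

*Proof.* Suppose $(m,f)$ exists. For $\lambda,\nu\in\Bbbk^\times$, multiplying $\Lambda^jE^k$ by $\lambda^{k-1}\nu^j$ is an operad automorphism. So we may assume $m_2=\mu$ and $f_2=b$.

Write $O(r)$ for operators that lower total tensor length by at least $r$. An element of arity $k$ lowers length by $k-1$. Put $Q=\hat m$ and $Z=F-1$, so that $Z=\hat b+O(2)$.

The operator $Q^2$ is a coderivation, and $QF-FQ$ is a coderivation along $F$. Both are determined by their projections to $V$. So (1) and (2) give
$$Q^2\in O(p+2),\qquad QF-FQ\in O(p+2).\tag{5}$$

*Step 1: the coproduct of the logarithm.* Let $\ell(z)=\sum_{i=1}^{p-1}(-1)^{i-1}z^i/i$. Comparing with the full logarithm over $\mathbb Q$ gives
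$$\ell(x+y+xy)\equiv\ell(x)+\ell(y)+(-1)^p\sum_{i=1}^{p-1}c_ix^iy^{p-i}\pmod{(x,y)^{p+1}}.$$
Both sides have $p$-integral coefficients. So the congruence holds over $\Bbbk$, where $(-1)^p=-1$.

Put $L=\ell(Z)$. Since $\Delta F=(F\otimes F)\Delta$, we may substitute $x=Z\otimes1$ and $y=1\otimes Z$. This gives
$$\Delta L=\Big(L\otimes1+1\otimes L-\sum_{i=1}^{p-1} c_i\,\hat b^{\,i}\otimes\hat b^{\,p-i}\Big)\Delta+O(p+1).\tag{6}$$

The projection $\pi L$ is a linear combination of $1$ and of iterated $\odot$-products of $f$. So it is an element
$$\eta=b+(\text{terms of arity}\ge3)$$
of degree zero in $G^s\otimes\Bbbk$.

Put $U=L-\hat\eta$. Then $\pi U=0$, and (6) also holds with $U$ in place of $L$. Use $\pi_q=(\pi\otimes\pi_{q-1})\Delta$ and induct on $q$. This shows that $U\in O(p)$, and that
$$\pi_2U=-\sum_{i=1}^{p-1} c_i\,\big(b^{(i)}\otimes b^{(p-i)}\big)\Delta+O(p+1).$$
Consequently $\pi QU=-\zeta+O(p+2)$.

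By (5), $QL-LQ\in O(p+2)$. Applying $\pi$ yields
$$[m,\eta]=\zeta\quad\text{in arities}\le p+2.\tag{7}$$

*Step 2: comparison with the derivation $\theta$.* Applying $\theta$ to (1) gives $[m,\theta m]=0$ in arities $\le p+2$. The arity 2 component of $\theta m$ is $b$. So $z=\eta-\theta m$ has degree zero, has components only in arities $\ge3$, and satisfies
$$[m,z]=\zeta\quad\text{in arities}\le p+2.\tag{8}$$

Suppose the lowest nonzero component $z_k$ has $k\le p$. It lies in $\Lambda^{k-1}E^k\otimes\Bbbk$, and (8) in arity $k+1$ says $\delta z_k=0$. By Lemma 3.2, $z_k=\delta h$ for some $h$ of arity $k-1\ge2$.

Replace $z$ by $z-[m,h]$. This raises the lowest arity of $z$. It preserves (8), because
$$[Q,[Q,\hat h]]=Q^2\hat h-\hat hQ^2\in O(p+2).$$

After finitely many such steps, $z$ has components only in arities $\ge p+1$. Then (8) says $\delta z_{p+1}=\zeta$, contradicting Lemma 3.3. ∎

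**Proof of "only if" in (A).** Suppose that $C_*(\mathcal D_2;R)$ is planar formal through arity $N$, and that a prime $p\le N-2$ is not invertible in $R$. Then $R$ has a residue field $\Bbbk$ of characteristic $p$.

By Proposition 3.1 and Lemma 2.1, $H_R$ contains a pair $(m,f)$ through arity $p+2$ in which $m_2$ and $f_2$ generate the two homogeneous parts of $H_R(2)$. Its image under $H_R\to G\otimes\Bbbk$ contradicts Proposition 3.4. ∎

## 4. The shuffle obstruction

Let $n\ge2$ and $P=C_*(\mathrm{FM}_n;R)$. Write $\varepsilon:P(k)\to R$ for the augmentations. Let $p$ be a prime that is not invertible in $R$. The following lemma is the observation of [CH, Remark 6.9].

**Lemma 4.1.** *The map $\varepsilon:P(p)\to R$ has no section in the derived category of $R[\Sigma_p]$-modules.*

*Proof.* The subgroup $\mathbb Z/p$ acts freely on $\mathrm{Conf}_p(\mathbb R^n)$. Taking homotopy orbits, a section would make $H_i(\mathbb Z/p;R)$ a retract of $H_i\big(\mathrm{Conf}_p(\mathbb R^n)/(\mathbb Z/p);R\big)$. The first group is $R/pR\ne0$ for all odd $i$. The second vanishes for $i>np$. ∎

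Symmetric formality through arity $p$ would give such a section, from the inclusion of $H_0$. This proves "only if" in (C).

A shuffle operad has no group actions. We will nevertheless construct a section from shuffle formality, using the following category.

An object of $\mathcal C$ is a pair $(S,a)$, where $S$ is a finite totally ordered set and $a:\{1,\dots,p\}\to S$ is any injection. A morphism $(S,a)\to(S',a')$ is a shuffle surjection $g$ with $ga=a'$. We identify each ordered set with some $\{1,\dots,k\}$, so that $\mathcal C$ is small. The group $\Sigma_p$ acts on $\mathcal C$ by precomposition on $a$.

**Lemma 4.2.** *The nerve of $\mathcal C$ is contractible.*

*Proof.* Fix an object $(S_0,a_0)$. Put $\Psi(S,a)=(S\times S_0,(a,a_0))$, with the lexicographic order. If $g$ is a shuffle surjection, then so is $g\times\mathrm{id}$. Hence $\Psi$ is a functor.

Both projections of $S\times S_0$ are shuffle surjections, since the minima of their fibres are $(s,\min S_0)$ and $(\min S,s_0)$ respectively. They give natural transformations from $\Psi$ to the identity functor and to a constant functor. ∎

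**Proof of "only if" in (B).** Put $h=(p-1)(n-1)$. Suppose that $P$ is formal through arity $h+3$ as a shuffle operad. We construct a section forbidden by Lemma 4.1.

*Step 1: a map from $C_\infty$.* Let $C=C_\infty\otimes R$, regarded as a shuffle operad. Let $C'\subset C$ be generated by the generators of arity $\le h+3$. It is $(h+3)$-cellular. Apply Lemma 2.1 to $C'\to\mathrm{Com}\otimes R\subset H_R$. We get a morphism $C'\to P$ sending the binary generator to a cycle that generates $H_0(P(2))$.

Let $\bar P$ be the quotient of $P$ by all chains of degree $>h$ and all boundaries of degree $h$. It inherits the operad structure and the maps $\rho_a$ and $\varepsilon$. By (F1), the map $P(p)\to\bar P(p)$ is a quasi-isomorphism.

The differential of a generator of $C$ of arity $k\ge h+4$ has degree $k-3>h$. Sending all such generators to zero therefore extends $C'\to\bar P$ to a morphism of dg shuffle operads
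$$\alpha:C\to\bar P.$$

The maps $\varepsilon\alpha:C(k)\to R$ send iterated composites of the binary generator to units. So they are quasi-isomorphisms. We denote them by $\varepsilon$ as well.

*Step 2: a bar construction.* For a shuffle surjection $g$, put $C[g]=\bigotimes_tC(g^{-1}t)$. Define
$$X_q=\bigoplus C(S_q)\otimes C[g_q]\otimes\dots\otimes C[g_1],$$
where the sum runs over all chains
$$(S_0,a_0)\xrightarrow{g_1}\cdots\xrightarrow{g_q}(S_q,a_q)$$
in $\mathcal C$. The face maps are as follows.

* Omitting $S_0$ applies $\varepsilon$ to all factors of $C[g_1]$.
* Omitting $S_i$, for $0<i<q$, uses the composition $C[g_{i+1}]\otimes C[g_i]\to C[g_{i+1}g_i]$.
* Omitting $S_q$ uses the composition $C(S_q)\otimes C[g_q]\to C(S_{q-1})$.

The face identities follow from associativity and from the fact that $\varepsilon$ is an operad map. Let $X$ be the total complex. The group $\Sigma_p$ acts on $X$ through its action on the markings $a_i$.

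Each $C(S)$ is a bounded free resolution of $R$. So applying $\varepsilon$ to all factors gives a quasi-isomorphism from $X$ to the chains on the nerve of $\mathcal C$. By Lemma 4.2, the resulting equivariant augmentation $X\to R$ is a quasi-isomorphism.

*Step 3: the section.* Define $X\to\bar P(p)$ to be $\rho_a\alpha$ on the summand of $X_0$ indexed by $(S,a)$, and zero on $X_q$ for $q>0$.

For $x\in C(S_1)$ and $y\in C[g_1]$, fact (F2) gives
$$\rho_{a_0}\alpha(x\circ y)=\varepsilon(y)\,\rho_{a_1}\alpha(x),$$
where $x\circ y$ is the composition along $g_1$. So our map agrees on the two faces of $X_1$, and it is a chain map. It is $\Sigma_p$-equivariant and respects the augmentations.

The diagram
$$R\xleftarrow{\ \sim\ }X\longrightarrow\bar P(p)\xleftarrow{\ \sim\ }P(p)$$
is thus a section of $\varepsilon$ in the derived category. This contradicts Lemma 4.1. ∎

## 5. Formality below the threshold

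Put
$$J=\Big\lfloor\frac{N-3}{n-1}\Big\rfloor .$$
The condition in (B) says exactly that $(J+1)!$ is invertible in $R$. For $n=2$ we have $J+1=N-2$. So "if" in (A) follows from "if" in (B).

We prove "if" in (B) and (C) together. Let $A=\mathbb Z[1/(J+1)!]$ in the shuffle case, and $A=\mathbb Z[1/N!]$ in the symmetric case. In both cases $(J+1)!$ is invertible in $A$.

In the symmetric case all maps below are taken equivariant. This is possible because, for $k\le N$, an $A[\Sigma_k]$-module that is projective over $A$ is projective.

### 5.1. The obstruction problem

Choose an $N$-cellular operad $M$ with an $N$-equivalence $M\to C_*(\mathrm{FM}_n;A)$, such that $M$ is nonnegatively graded and of finite rank in each arity and degree. To construct it, proceed by induction on the arity, and in each arity adjoin generators degree by degree to kill the homology of the mapping cone. Finitely many generators suffice in each degree, because $A$ is noetherian and $H(k)$ is finitely generated.

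Let $B$ be the part of the reduced bar construction of $H_A$ in arities $\le N$. Let $B_r$ be spanned by the trees with $r$ vertices, so that $1\le r\le N-1$. A tree in $B_r$ whose labels have total weight $j$ has degree $j(n-1)+r$.

Write $\partial:B_r\to B_{r-1}$ for the bar differential, and $\star$ for the convolution product. Let $\kappa:B\to H_A$ be the canonical twisting morphism. It is supported on $B_1$ and satisfies $\kappa\partial+\kappa\star\kappa=0$.

A morphism $\Omega B\to M$ is a family of maps $\alpha_r:B_r\to M$ of degree $-1$ satisfying
$$d\alpha_r+o_r=0,\qquad\text{where}\quad o_r=\alpha_{r-1}\partial+\sum_{s+t=r}\alpha_s\star\alpha_t.\tag{9}$$
If (9) holds for all indices below $r$, then $o_r$ takes values in cycles. It therefore defines a map $[o_r]:B_r\to H_A$ of degree $-2$. We can choose $\alpha_r$ if and only if $[o_r]=0$.

We always take $\alpha_1$ to be a lift of $\kappa$ to cycles. Then $[o_2]=0$. A full solution gives $N$-equivalences
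$$H_A\longleftarrow\Omega B\longrightarrow M\tag{10}$$
that induce the identity on homology. The same discussion applies after extension of scalars.

### 5.2. The $p$-adic solution

**Lemma 5.1.** *Let $p$ be a prime that is not invertible in $A$, and put $M_p=M\otimes_A\mathbb Z_p$. There is a morphism $\chi:M_p\to H_{\mathbb Z_p}$ inducing the identity on homology in arities $\le N$.*

*Proof.* Since $p$ does not divide $(J+1)!$, we have $J<p-1$. Choose $u\in\mathbb Z_p^\times$ whose reduction $\bar u$ generates $\mathbb F_p^\times$. By (F4) and Lemma 2.1, $M_p$ has an endomorphism $\varphi$ that acts by $u^j$ on homology of weight $j$ in arities $\le N$.

For $c\in\mathbb F_p^\times$ with a lift $\tilde c\in\mathbb Z_p$, let $M^c\subset M_p$ be the part on which $\varphi-\tilde c$ is topologically nilpotent. In each arity and degree, apply Hensel's lemma to the characteristic polynomial of $\varphi$. It shows that $M'=\bigoplus_cM^c$ is a direct summand of $M_p$ as a complex.

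The compositions commute with $\varphi$, so they send $M^c\otimes M^{c'}$ into $M^{cc'}$. Thus $M'$ is a suboperad graded by $\mathbb F_p^\times$. In arities $\le N$, the homology of $M^c$ is the sum of the weight $j$ parts of $H_{\mathbb Z_p}$ with $\bar u^j=c$.

We solve (9) in $M'$, requiring each $\alpha_r$ to send trees of weight $j$ into $M^{\bar u^j}$. Then $[o_r]$ sends such a tree into
$$H_{j(n-1)+r-2}\big(M^{\bar u^j}\big).$$
This group vanishes unless $r-2=i(n-1)$ with $p-1$ dividing $i$. For $3\le r\le N-1$ we would have $0<i\le J<p-1$, which is impossible.

So all obstructions vanish, and we obtain (10) over $\mathbb Z_p$. Lemma 2.1, applied to the identity of $M_p$, now gives $\chi$. ∎

### 5.3. Descent

We now solve (9) over $A$. Let $3\le r\le N-1$, and suppose $\alpha_1,\dots,\alpha_{r-1}$ satisfy their equations.

Adding a cycle-valued map to $\alpha_{r-1}$ preserves these equations. If its homology class is $x$, then $[o_r]$ changes by
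$$Dx=x\partial+\kappa\star x+x\star\kappa,$$
where
$$D:\operatorname{Hom}_{-1}(B_{r-1},H_A)\to\operatorname{Hom}_{-2}(B_r,H_A).$$
So it suffices to show that $[o_r]\in\operatorname{im}D$.

The cokernel of $D$ is a finitely generated $A$-module, and its formation commutes with flat extension of scalars. An element of such a module is zero if it becomes zero over $\mathbb Z_p$ for every prime $p$ that is not invertible in $A$. So fix such a prime and extend scalars to $\mathbb Z_p$.

Put $\beta=\sum_{s<r}\chi\alpha_s:B\to H_{\mathbb Z_p}$, with $\chi$ as in Lemma 5.1. Then $\beta|_{B_1}=\kappa$. The map $\beta\partial+\beta\star\beta$ vanishes on $B_s$ for $s<r$, and it equals $[o_r]$ on $B_r$.

Let $\Phi$ be the endomorphism of the graded cooperad $B$ determined by $\kappa\Phi=\beta$. The operator $\Theta=\Phi\partial-\partial\Phi$ is a coderivation along $\Phi$, and
$$\kappa\Theta=\beta\partial+\beta\star\beta.$$
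Hence $\Theta$ lowers the number of vertices by at least $r-1$, and $\kappa\Theta|_{B_r}=[o_r]$.

For degree reasons, $\beta|_{B_s}=0$ unless $n-1$ divides $s-1$. So $Z=\Phi-1$ lowers the number of vertices by at least $n-1$. We have $(J+2)(n-1)\ge N-1$. Therefore $Z^{J+2}=0$. Likewise, every product of $J+2$ factors $Z\otimes1$ or $1\otimes Z$ vanishes on the image of the partial decomposition maps of $B$.

Since $(J+1)!$ is invertible, we can define
$$L=\sum_{i=1}^{J+1}\frac{(-1)^{i-1}}{i}Z^i.$$
The identity $\log\big((1+x)(1+y)\big)=\log(1+x)+\log(1+y)$, taken modulo $(x,y)^{J+2}$, shows that $L$ is a coderivation.

We have
$$Z^i\partial-\partial Z^i=\sum_{a=0}^{i-1}Z^a\,\Theta\,Z^{i-1-a}.$$
For $i\ge2$ this lowers the number of vertices by at least $r$, so it vanishes on $B_r$. Hence $L\partial-\partial L=\Theta$ on $B_r$.

Put $x=\kappa L$. Since $L$ is a coderivation,
$$\kappa\partial L=-(\kappa\star\kappa)L=-(x\star\kappa+\kappa\star x).$$
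Consequently
$$[o_r]=\kappa(L\partial-\partial L)|_{B_r}=D\big(x|_{B_{r-1}}\big).$$
This proves that $[o_r]\in\operatorname{im}D$ and completes the induction.

We have obtained $N$-equivalences
$$H_A\longleftarrow\Omega B\longrightarrow M\longrightarrow C_*(\mathrm{FM}_n;A).$$
In each arity, all four terms are bounded-below complexes of projective $A$-modules. So the maps remain $N$-equivalences after tensoring with any commutative $A$-algebra $R$. By (F2), this proves the "if" directions and completes the proof of the Theorem. ∎
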